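\documentclass[10pt]{amsart}
\usepackage{a4wide,amsmath,amssymb,amsthm,enumitem}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}
\allowdisplaybreaks

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\D}{\mathbb D}
\newcommand{\Sp}{\mathbb S^2}
\newcommand{\cM}{\mathcal M}
\newcommand{\cE}{\mathcal E}
\newcommand{\cT}{\mathcal T}
\newcommand{\cU}{\mathcal U}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\bH}{\boldsymbol H}
\newcommand{\Eex}{E_{\rm ex}}
\newcommand{\eps}{\epsilon}
\newcommand{\dd}{\,{\rm d}}
\newcommand{\ddt}{\frac{\rm d}{{\rm d}t}}
\newcommand{\ip}[1]{\langle #1\rangle}

\title{Finite-time collapse of chiral skyrmions under the Landau-Lifshitz-Gilbert equation}
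\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the planar Landau-Lifshitz-Gilbert equation for a ferromagnet with Dzyaloshinskii-Moriya interaction. For every positive damping we prove that smooth skyrmions can collapse in finite time, and we determine the exact energy threshold for global regularity in each topological sector. For small skyrmions we compute the critical helicity and the collapse time to leading order. Collapse persists under spin currents and for almost every realization of a spatially smooth thermal noise. The proof uses no symmetry: if all solutions stayed smooth, the flow would contract the generator of $\pi_1(SO(3))$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Chiral skyrmions are localized whirls of the magnetization in thin films without inversion symmetry. Their appeal as carriers of information rests on their degree, which cannot change during a continuous evolution. In the plane, however, the exchange energy is scale invariant, and a skyrmion can be shrunk to a point at finite cost. Whether the degree is protected is therefore a question about the regularity of the equation of motion.

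We consider magnetization fields $M:\R^2\to\Sp$ with energy
\begin{equation}\label{eq:E}
E(M)=\int_{\R^2}\Big(\frac12|\nabla M|^2+\kappa\ip{M-e_3,\nabla\times M}+V(M)\Big)\dd x .
\end{equation}
Here $\kappa$ is the strength of the Dzyaloshinskii-Moriya interaction (DMI), and $V$ collects the Zeeman and anisotropy terms. With the effective field $\bH(M)=\Delta M-2\kappa\nabla\times M-\nabla V(M)$ and a damping constant $\alpha>0$, the Landau-Lifshitz-Gilbert equation (LLG) is
\begin{equation}\label{eq:LLG}
\partial_tM=-M\times\bH(M)-\alpha M\times(M\times\bH(M)).
\end{equation}
Goldys, Jiao and Melcher \cite{GJM} showed that topological patterns survive fluctuating currents in frustrated magnets, where a biharmonic term makes concentration infinitely expensive. For chiral models such as \eqref{eq:E}, they singled out the alternative between global regularity and finite-time blow-up as a major open problem. The purpose of this paper is to decide it.

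For pure exchange, $\kappa=0$ and $V=0$, much is known. A singularity requires a harmonic sphere to bubble off \cite{Struwe,GuoHong,Harpes}. This gives global regularity below the energy $4\pi$, and below $8\pi$ in degree zero \cite{ChungHan}. Singular solutions were constructed for the harmonic map flow in \cite{CDY,RS,DPW}, for the undamped equation in \cite{MRR}, and for LLG by Xu and Zhao \cite{XuZhao} in the equivariant class and by Wei, Zhang and Zhou \cite{WZZ} without symmetry. In the presence of DMI, skyrmions exist as minimizers with energy below $4\pi$ \cite{Melcher}. D\"oring and Melcher \cite{DM} proved regularity of current-driven skyrmions on time intervals on which the energy stays below $4\pi$, and anticipated blow-up once this level is reached. We know of no earlier proof of blow-up for \eqref{eq:LLG} with $\kappa\ne0$. Although the DMI is of lower order, the force it exerts on a bubble does not fade as the bubble shrinks. It is the force that holds the skyrmion open.

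We show that this same force drives a collapse. Describe a small skyrmion of radius $\lambda$ and helicity $\theta$ by the complex number $z=\lambda e^{i\theta}$, as in the formal reduction of \cite{BMSl}. Its energy is close to $4\pi-8\pi\kappa\operatorname{Im}z$, and formally
\begin{equation}\label{eq:ODE}
\tfrac12|\log\lambda|\,\dot z\approx\kappa(1+i\alpha).
\end{equation}
A small circle of initial values around $z=0$ is thus translated until it no longer encloses the origin, and one of its points has to pass through $z=0$ on the way. This agrees with the picture of van den Berg and Williams \cite{vdBW}, based on asymptotics and numerics, in which blow-up separates bubbles that rotate in opposite directions.

The difficulty is that \eqref{eq:ODE} says nothing about a solution that lingers at an extremely small scale. We overcome it with a truncated Cauchy transform $\cZ$ of the solution. Its time derivative is explicit up to an error controlled by the dissipation, \emph{uniformly in the size of the bubble}. Consequently every solution from the circle that stays smooth ends with a helicity in a fixed half-plane. Since the initial circle generates $\pi_1(SO(3))$, they cannot all stay smooth. Topological selection of unstable parameters also occurs in constructions such as \cite{MRR,XuZhao}, but here no approximate singular solution and no linearized evolution are needed. We rely on the rigidity of degree one harmonic maps \cite{BMS,ToppingRigidity}. We also borrow the use of a Bochner inequality for the small Bogomolny defect from Topping \cite{ToppingRepulsion}, the interpretation of DMI as a gauge field from \cite{Melcher,BRS}, and the moving frame for spin currents from \cite{DM}.

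The argument is pathwise. It allows spin-transfer torques, spatially uniform current fluctuations that are white in time, and thermal noise. The critical initial datum then depends on the sample. We make no claim on the probability of blow-up for a fixed datum; see \cite{Hocquet} for an equivariant result of that kind. We do not treat transport noise that is both white in time and space dependent, and we do not determine the blow-up rate.

The equation and the main results (Theorems \ref{thm:threshold}--\ref{thm:general}) are stated in Section \ref{sec:results}. Section \ref{sec:uniform} contains estimates near a small bubble that are uniform in its scale. In Section \ref{sec:motion} we derive the law of motion and the topological obstruction. The theorems are proved in Section \ref{sec:proofs}. Appendix \ref{sec:appendix} collects geometric formulae and the local theory.

\section{Problem formulation and results}\label{sec:results}

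\subsection{Notation and the equation}
We identify $\R^2$ and $e_3^\perp\subset\R^3$ with $\C$. We write $\|\cdot\|$ for the norm of $L^2(\R^2)$, $\D_r$ for the disc of radius $r$ about the origin, and $R_\theta$ for the rotation by $\theta$ about $e_3$. Let $A_jp=e_j\times p$, so that $\nabla\times M=A_1\partial_1M+A_2\partial_2M$, and let $\nabla_v=v\cdot\nabla$. We fix a smooth non-increasing function $\chi$ with $\chi=1$ on $[0,1]$ and $\chi=0$ on $[2,\infty)$.

For a map $u$ into $\Sp$ we set $JY=u\times Y$ and
\[
\tau=\Delta u+|\nabla u|^2u,\qquad B=\partial_1u-J\partial_2u,\qquad \omega=\ip{u,\partial_1u\times\partial_2u}.
\]
These are the tension field, the Bogomolny defect and the charge density. The exchange energy and the degree are
\[
\Eex(u)=\tfrac12\|\nabla u\|^2,\qquad Q(u)=\frac1{4\pi}\int_{\R^2}\omega\dd x .
\]
Let $\cM$ be the space of maps $M:\R^2\to\Sp$ with $M-e_3\in H^1$. We denote by $\cM^\infty$ the subset where $M-e_3\in H^k$ for all $k$, and by $\cM_c$ the subset where $M-e_3\in C_c^\infty$. The set $\cM_c$ is dense in $\cM$, and $Q$ is continuous and integer valued on $\cM$; see \cite{DM}.

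Throughout, $\alpha>0$ and $\kappa,\gamma\in\R$. The potential $V\in C^\infty(\Sp)$ satisfies $V(e_3)=0$ and $\nabla V(e_3)=0$. The spin velocity $v$ belongs to $C([0,\infty);C^k_b(\R^2;\R^2))$ for all $k$. Put
\[
F(t,x,M)=-M\times\bH(M)-\alpha M\times(M\times\bH(M))-\nabla_vM-\gamma M\times\nabla_vM .
\]
Let $X$ be a planar Brownian motion with arbitrary covariance, and let $W$ be an independent Wiener process with values in $H^k(\R^2;\R^3)$ for all $k$. We consider
\begin{equation}\label{eq:SLLG}
{\rm d}M=F(t,x,M)\dd t-\sum_{j=1}^2\partial_jM\circ{\rm d}X_j+M\times\circ\,{\rm d}W,\qquad M(0)=M_0\in\cM^\infty .
\end{equation}
For $v=0$, $X=0$ and $W=0$ this is \eqref{eq:LLG}.

We solve \eqref{eq:SLLG} for all initial data at once by the Doss-Sussmann transformation; compare \cite{GLT}. Let $S(t,x)\in SO(3)$ solve the linear equation ${\rm d}(Sp)=Sp\times\circ\,{\rm d}W(t,x+X(t))$ for $p\in\R^3$, with $S(0)=I$. Almost surely $S-I\in C([0,\infty);H^k)$ for all $k$. We fix such a sample from now on. By the It\^o-Wentzell formula, the substitution $M(t,x+X(t))=S(t,x)N(t,x)$ turns \eqref{eq:SLLG} into
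\begin{equation}\label{eq:N}
\partial_tN=S^{-1}F(t,x+X(t),SN),\qquad N(0)=M_0,
\end{equation}
and we take \eqref{eq:N} as the meaning of \eqref{eq:SLLG}. It has the form
\begin{equation}\label{eq:general}
\partial_tN=(\alpha-J)\tau(N)+G,\qquad G=\sum_{j=1}^2G_j(t,x,N)\partial_jN+G_0(t,x,N).
\end{equation}
Here $G$ is tangent to the sphere, the coefficients are continuous in time with values in $C^k_b$, and $G_0(t,\cdot,e_3)$ is continuous with values in $H^k$, for all $k$. By Lemma \ref{lem:local} there is a unique solution in $\cM^\infty$ on a maximal interval $[0,T^*(M_0))$. If $T^*<\infty$, then energy concentrates and the gradient is unbounded (Lemma \ref{lem:bubbling}).

For $z\in\C\setminus\{0\}$ the Belavin-Polyakov profile of radius $|z|$ and helicity $\arg z$ is
\[
U_z(x)=\Big(\frac{2zx}{|x|^2+|z|^2},\frac{|x|^2-|z|^2}{|x|^2+|z|^2}\Big),\qquad U:=U_1 .
\]
It satisfies $B=0$, $Q=-1$ and $U_{\lambda e^{i\theta}}=R_\theta U(\cdot/\lambda)$. Its truncation is
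\[
\widehat U_z=\frac{(2w,1-|w|^2)}{1+|w|^2}\in\cM_c,\qquad w(x)=\frac{z\,\chi(|x|)}{\bar x}.
\]
Then $\widehat U_z=U_z$ on $\D_1$ and $Q(\widehat U_z)=-1$. As $z\to0$ we have $\|\widehat U_z-e_3\|\to0$, and both $\Eex(\widehat U_z)$ and $E(\widehat U_z)$ tend to $4\pi$.

\subsection{Main results}
For $q\in\Z$ define
\[
\cE_q=\inf\{E(M):M\in\cM,\ Q(M)=q\},\qquad \cE_q^*=4\pi+\min\{\cE_{q-1},\cE_{q+1}\},
\]
where the value $-\infty$ is allowed.

\begin{theorem}\label{thm:threshold}
Consider the deterministic equation \eqref{eq:LLG}, and let $q\in\Z$.
\begin{enumerate}[label=(\roman*)]
\item If $M_0\in\cM^\infty$, $Q(M_0)=q$ and $E(M_0)\le\cE_q^*$, then $T^*(M_0)=\infty$.
\item For every $\cE>\cE_q^*$ and $T>0$ there is $M_0\in\cM_c$ with $Q(M_0)=q$, $E(M_0)<\cE$ and $T^*(M_0)<T$.
\end{enumerate}
\end{theorem}

Part (i) follows from standard bubbling analysis; the main point is (ii). If $V(M)\ge\frac{\kappa^2}2|M-e_3|^2$, then $E\ge0$ because $\|\nabla\times M\|\le\|\nabla M\|$. In this ferromagnetic regime $\cE_0=0$, so the threshold for skyrmions is exactly $\cE_{-1}^*=4\pi$.

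The next result identifies skyrmions that collapse. For $\kappa\neq0$ set
\[
t_\lambda=\frac{\lambda|\log\lambda|}{2|\kappa|\sqrt{1+\alpha^2}},\qquad e^{i\theta_*}=-\frac{\kappa}{|\kappa|}\,\frac{1+i\alpha}{\sqrt{1+\alpha^2}} .
\]

\begin{theorem}\label{thm:collapse}
Let $\kappa\ne0$ and $L>1$. Almost surely, the following holds for \eqref{eq:SLLG}. For all sufficiently small $\lambda>0$, the set
\[
\Theta_\lambda=\big\{\theta\in\R/2\pi\Z:\ T^*(\widehat U_{\lambda e^{i\theta}})\le Lt_\lambda\big\}
\]
is not empty. As $\lambda\to0$, uniformly in $\theta\in\Theta_\lambda$,
\[
\theta\to\theta_*\qquad\text{and}\qquad T^*(\widehat U_{\lambda e^{i\theta}})=(1+o(1))\,t_\lambda .
\]
For these data the skyrmion is annihilated: as $t\uparrow T^*$, the solution converges in $L^2$ to a map $M_*\in\cM$ with $Q(M_*)=0$ and $\Eex(M_*)=o(1)$.
\end{theorem}

To leading order, the critical helicity and the collapse time do not depend on the potential, the current or the noise. Finally, singularities occur over every background.

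\begin{theorem}\label{thm:general}
Let $\kappa\in\R$. Almost surely, the following holds for \eqref{eq:SLLG}. For every $M^b\in\cM$, every $\delta>0$ and either sign, there is $M_0\in\cM_c$ with $Q(M_0)=Q(M^b)\pm1$ and
\[
\|M_0-M^b\|<\delta,\qquad |E(M_0)-E(M^b)-4\pi|<\delta,\qquad T^*(M_0)<\delta .
\]
\end{theorem}

In particular, \eqref{eq:SLLG} almost surely fails to generate a global smooth flow. The proofs use only the continuity in time of $v$, $X$ and $S$, so $v$ may be random as well.

\section{Uniform estimates near a small bubble}\label{sec:uniform}

\subsection{The rescaled equation}
After a change of frame and a parabolic rescaling, both blow-up theorems reduce to the following situation. Fix a smooth map $P$ from a neighbourhood of $0\in\R^2$ to $SO(3)$ with $P(0)=I$ and
\begin{equation}\label{eq:b}
b:=\partial_1P(0)e_3-e_3\times\partial_2P(0)e_3\neq0 .
\end{equation}
Note that $b\in e_3^\perp=\C$. Fix also constants $\sigma,C_0>0$ and two functions of a small parameter $\eps>0$,
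\[
\mu=o(\eps),\qquad \lambda_0=(\sigma+o(1))\frac{\eps}{|\log\eps|}.
\]

\begin{definition}\label{def:adm}
Let $t_1\le1$, and let $u:[0,t_1]\times\R^2\to\Sp$ be such that $u$ and $\partial_tu$ have bounded continuous spatial derivatives of all orders. We call $u$ \emph{admissible with helicity $\theta$} if
\begin{enumerate}[label={\rm(A\arabic*)}]
\item $\partial_tu=(\alpha-J)\tau+f$, where $|f|\le\mu(1+|x|)(1+|\nabla u|)+C_0\eps|B|$;
\item $\|\nabla u(t)\|\le C_0$ for all $t$;
\item $u(0,x)=P(\eps x)U_{\lambda_0e^{i\theta}}(x)$ for $|x|\le\eps^{-1/2}$.
\end{enumerate}
\end{definition}

In Sections \ref{sec:uniform} and \ref{sec:motion}, $u$ is admissible and $\eps$ is small. The symbols $\lesssim$, $O(\cdot)$ and $o(\cdot)$ refer to $\eps\to0$ and are uniform in $u$, $\theta$, $t_1$ and $t$. In particular they do not depend on how strongly $u(t)$ is concentrated.

\subsection{Weighted energy estimates}
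Let $\rho=e^{-|x|}$, $\|g\|_\rho^2=\int|g|^2\rho\dd x$ and $\psi=\min\{|x|,1\}$. By (A1) and (A2),
\begin{equation}\label{eq:f}
\|f\|_\rho\lesssim\mu+\eps\|B\|_\rho,\qquad \|\partial_tu\|_\rho\lesssim\|\tau\|_\rho+\|f\|_\rho .
\end{equation}

\begin{lemma}\label{lem:rough}
We have $\|B(0)-\eps b\|_\rho=o(\eps)$. For all $t$,
\[
\|B\|_\rho+\|u-e_3\|_\rho+\|\psi\nabla u\|_\rho\lesssim\eps,\qquad \int\chi(|x|)\,\omega\dd x=-4\pi+o(1).
\]
\end{lemma}

\begin{proof}
Let $U^0=U_{\lambda_0e^{i\theta}}$. The explicit formula gives
\[
\|U^0-e_3\|_\rho+\|\psi\nabla U^0\|_\rho\lesssim\lambda_0|\log\lambda_0|^{1/2}=o(\eps).
\]
Since $B(U^0)=0$, assumption (A3) yields $B(0)=\eps b+O(\eps^2|x|+\eps|U^0-e_3|)$ for $|x|\le\eps^{-1/2}$. The region $|x|>\eps^{-1/2}$ is negligible because of the weight and (A2). All claims at $t=0$ follow.

We use \eqref{eq:weighted}, together with $|\nabla\rho|=\rho$ and $\ip{\tau,\partial_tu}=\alpha|\tau|^2+\ip{\tau,f}$. By \eqref{eq:f} and Young's inequality,
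\[
\ddt\|B\|_\rho^2+\alpha\|\tau\|_\rho^2\lesssim\|B\|_\rho^2+\mu^2 .
\]
Gronwall's inequality gives $\|B\|_\rho\lesssim\eps$ and $\int_0^{t_1}\|\partial_tu\|_\rho^2\dd t\lesssim\eps^2$. Hence $\|u-e_3\|_\rho\lesssim\eps$.

Next we apply \eqref{eq:charge} with $\phi=\rho\psi^2$, for which $|\nabla\phi|\le3\rho\psi$. Since $|\nabla u|^2=|B|^2-2\omega$,
\[
\|\psi\nabla u(t)\|_\rho^2\lesssim\eps^2+\int_0^t\|\partial_tu\|_\rho\|\psi\nabla u\|_\rho\dd s .
\]
Thus $\|\psi\nabla u\|_\rho\lesssim\eps$. The last claim follows from \eqref{eq:charge} with $\phi=\chi(|x|)$.
\end{proof}

To a triple $(a,\lambda,R)\in\R^2\times(0,\infty)\times SO(3)$ we associate the harmonic map
\begin{equation}\label{eq:cU}
\cU(x)=R\,U\Big(\frac{x-a}\lambda\Big),\qquad |\nabla\cU|^2=\frac{8\lambda^2}{(|x-a|^2+\lambda^2)^2}.
\end{equation}

\begin{lemma}\label{lem:bubble}
There is a constant $C_1$ such that for every $t$ some triple $(a,\lambda,R)$ satisfies
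\begin{equation}\label{eq:bubble}
\|\nabla(u(t)-\cU)\|_{L^2(\D_4)}\le C_1\eps,\qquad |a|\le C_1\eps,\qquad \lambda\le C_1\eps|\log\eps|^{-1/2}.
\end{equation}
At $t=0$ one can take $(0,\lambda_0,R_\theta)$.
\end{lemma}

We call any triple satisfying \eqref{eq:bubble} a \emph{bubble} of $u(t)$.

\begin{proof}
By Lemma \ref{lem:rough} there is $r\in(4,5)$ with $\int_{\partial\D_r}(|\nabla u|^2+|u-e_3|^2)\lesssim\eps^2$. In particular $|u-e_3|\lesssim\eps$ on $\partial\D_r$. Let $u^\sharp=u$ in $\D_r$. Outside $\D_r$, let $u^\sharp$ be the projection to $\Sp$ of
\[
e_3+\chi(|x|/r)\big(u(rx/|x|)-e_3\big).
\]
The exchange energy of $u^\sharp$ outside $\D_1$ is $O(\eps^2)$. By Lemma \ref{lem:rough} its degree is $-1+o(1)$, hence equal to $-1$. Therefore $\Eex(u^\sharp)-4\pi=\frac12\|B(u^\sharp)\|^2\lesssim\eps^2$, and Theorem \ref{thm:rigidity} gives $\cU$ with $\|\nabla(u^\sharp-\cU)\|\lesssim\eps$.

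It follows that $\|\psi\nabla\cU\|\lesssim\eps$. By \eqref{eq:cU}, the disc $|x-a|<\lambda$ contributes at least $c\min\{1,|a|+\lambda\}^2$ to $\|\psi\nabla\cU\|^2$. Hence $|a|+\lambda\le C\eps$. The annulus $2C\eps<|x-a|<\frac12$ then contributes at least $c\lambda^2|\log\eps|$, which gives the bound on $\lambda$. The last assertion follows from (A3) after enlarging $C_1$.
\end{proof}

\begin{lemma}\label{lem:stable}
There is $\eta>0$ with the following property for small $\eps$. Let $u$ and $u'$ be time slices of admissible maps, with bubbles $(a,\lambda,R)$ and $(a',\lambda',R')$. If $\|u-u'\|_{L^2(\D_4)}\le\eta\lambda$, then
\[
\frac{|a-a'|+|\lambda-\lambda'|}{\lambda}+|R-R'|\le\frac1{10},
\]
where matrices are measured in the operator norm.
\end{lemma}

\begin{proof}
Suppose this fails along a sequence with $\eta\to0$ and $\eps\to0$. Substitute $x=a+\lambda y$ and apply $R^{-1}$, so that $\cU$ becomes $U$ and the domains exhaust the plane. Then $\nabla(u-U)$, $u-u'$ and $\nabla(u'-\cU')$ tend to zero in $L^2_{\rm loc}$. Hence $\nabla\cU'\to\nabla U$ in distributions.

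If the rescaled parameters $(a',\lambda')$ left every compact subset of $\R^2\times(0,\infty)$, then $\nabla\cU'$ would tend weakly to zero. So a subsequence of the rescaled triples converges. The gradient of \eqref{eq:cU} determines the triple, so the limit is $(0,1,I)$. This is a contradiction.
\end{proof}

We now improve the bounds from $O(\eps)$ to $o(\eps)$ by subtracting the defect of the background.

\begin{lemma}\label{lem:fine}
We have
\[
\sup_t\|B-\eps b\|_\rho^2+\int_0^{t_1}\big(\|\tau\|_\rho^2+\|\partial_tu\|_\rho^2\big)\dd t=o(\eps^2).
\]
\end{lemma}

\begin{proof}
Let $(a,\lambda,R)$ be a bubble of $u(t)$, and let $r_1=\sqrt{\lambda\eps}$. By \eqref{eq:cU}, \eqref{eq:bubble} and Lemma \ref{lem:rough}, the weighted norm of $\nabla u$ on $|x-a|>r_1$ is $O(\lambda/r_1+\eps)$. Splitting the integral at this radius and using $\lambda=o(\eps)$, we find
\begin{equation}\label{eq:mixed}
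\int|u-e_3||\nabla u|\rho\dd x\lesssim r_1+\eps\Big(\frac\lambda{r_1}+\eps\Big)=o(\eps).
\end{equation}
Put $\widetilde B=B-\eps b$ and $\xi=\partial_1\rho\,b+\partial_2\rho\,e_3\times b$. We have
\[
\ip{B,b}=\ip{\partial_1u,b}+\ip{\partial_2u,e_3\times b}+O(|u-e_3||\nabla u|).
\]
Integration by parts and \eqref{eq:mixed} give $\int\ip{B,b}\rho\dd x=-\int\ip{u-e_3,\xi}\dd x+o(\eps)$. Therefore
\[
\mathcal F:=\frac12\|B\|_\rho^2+\eps\int\ip{u-e_3,\xi}\dd x+\frac12\|\eps b\|_\rho^2=\frac12\|\widetilde B\|_\rho^2+o(\eps^2).
\]
By \eqref{eq:weighted},
\[
\ddt\mathcal F=-\int\ip{\tau,\partial_tu}\rho\dd x-\int\ip{\partial_1\rho\,B+\partial_2\rho\,JB-\eps\xi,\partial_tu}\dd x .
\]
The first factor in the last integral is $O(\rho|\widetilde B|+\eps\rho|u-e_3|)$. With \eqref{eq:f} and Lemma \ref{lem:rough} we obtain
\[
\ddt\mathcal F+\frac\alpha2\|\tau\|_\rho^2\le C\|\widetilde B\|_\rho^2+o(\eps^2)\le2C\mathcal F+o(\eps^2).
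\]
Since $\mathcal F(0)=o(\eps^2)$, Gronwall's inequality and \eqref{eq:f} complete the proof.
\end{proof}

\subsection{Estimates in the core and the neck}
By Lemma \ref{lem:fine} we can fix $\ell=\ell(\eps)\to0$ so slowly that
\begin{equation}\label{eq:ell}
\ell\ge|\log\eps|^{-1},\qquad \sup_t\|B-\eps b\|_\rho=o(\ell\eps).
\end{equation}
The positive continuous function
\[
\cT(t)=\|\tau\|_{L^2(\D_4)}+\|\partial_tu\|_{L^2(\D_4)}+\ell^{-1}\|B-\eps b\|_{L^2(\D_4)}+\eps|\log\ell|^{-1/2}
\]
then satisfies
\begin{equation}\label{eq:T}
\int_0^{t_1}(\cT+\cT^2)\dd t=o(\eps).
\end{equation}
At individual times $\cT$ may be large, and the estimates below do not assume otherwise.

\begin{lemma}\label{lem:bochner}
For every Lipschitz function $\zeta\ge0$ supported in $\D_4$,
\[
\|\nabla(\zeta|B|)\|+\big\|\zeta|B||\nabla u|\big\|\lesssim\|\zeta\tau\|+\big\||\nabla\zeta||B|\big\| .
\]
\end{lemma}

\begin{proof}
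Apply \eqref{eq:bochner} to $Y=\zeta B$. By \eqref{eq:basic}, $(D_1+JD_2)Y=\zeta\tau+\partial_1\zeta\,B+\partial_2\zeta\,JB$. Since $|\partial_j|Y||\le|D_jY|$, we obtain the claim with the additional term $\|\zeta|B|^2\|$ on the right. The embedding $W^{1,1}\hookrightarrow L^2$ gives
\[
\big\|\zeta|B|^2\big\|\lesssim\big\|\nabla(\zeta|B|^2)\big\|_{L^1}\lesssim\|B\|_{L^2(\D_4)}\Big(\|\nabla(\zeta|B|)\|+\big\||\nabla\zeta||B|\big\|\Big).
\]
As $\|B\|_{L^2(\D_4)}\lesssim\eps$, this term can be absorbed.
\end{proof}

We call $(a,\lambda)$ a \emph{centre} of $u(t)$ if $|a-a'|+|\lambda-\lambda'|\le\lambda'/2$ for every bubble $(a',\lambda',R)$ of $u(t)$.

\begin{lemma}\label{lem:neck}
Let $(a,\lambda)$ be a centre of $u(t)$, let $r=|x-a|$, and let $\Omega=\{\lambda<r<2\ell\}$. Then
\begin{gather}
\frac1\lambda\|B\|_{L^2(r<2\lambda)}+\int_\Omega\frac{|B|}r\dd x\lesssim\cT,\label{eq:core}\\
\int_\Omega\frac{|\nabla u|}r\dd x\lesssim1+\cT,\qquad \int_\Omega\frac{|B||\nabla u|}r\dd x\lesssim\cT+\cT^2.\label{eq:neck}
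\end{gather}
\end{lemma}

\begin{proof}
\textbf{Step 1.} Size of the defect.

Let $\zeta=1$ for $r\le2\ell$, $\zeta=\log r/\log(2\ell)$ for $2\ell\le r\le1$, and $\zeta=0$ for $r\ge1$. Then $\|\nabla\zeta\|\lesssim|\log\ell|^{-1/2}$ and $|\nabla\zeta|\le\ell^{-1}$. Writing $B=\eps b+(B-\eps b)$, we get $\||\nabla\zeta||B|\|\lesssim\cT$. By Lemma \ref{lem:bochner}, the function $\beta=\zeta|B|$ satisfies
\begin{equation}\label{eq:beta}
\|\nabla\beta\|+\big\|\beta|\nabla u|\big\|\lesssim\cT .
\end{equation}
In particular $\|\beta\|_{L^4}\lesssim\cT$, which bounds the integral in \eqref{eq:core}.

For $r<2\lambda$, a bubble of $u(t)$ satisfies $|\nabla\cU|\ge2c/\lambda$ with a universal $c>0$. By \eqref{eq:bubble} and Chebyshev's inequality, $|\nabla u|\ge c/\lambda$ on a subset $\Omega_0$ of this disc with measure at least $\lambda^2$. Poincar\'e's inequality and \eqref{eq:beta} give
\[
\int_{r<2\lambda}\beta^2\dd x\lesssim\int_{\Omega_0}\beta^2\dd x+\lambda^2\|\nabla\beta\|^2\lesssim\lambda^2\cT^2 .
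\]
This proves \eqref{eq:core}.

Let $\beta_s$ be the root mean square of $\beta$ on the disc $r<s$. We have shown that $\beta_{2\lambda}\lesssim\cT$, and also $\beta_s\lesssim\cT$ for $\frac12\le s\le2$. Poincar\'e's inequality gives $|\beta_{2s}-\beta_s|\lesssim\|\nabla\beta\|$. Put $s_j=2^j\lambda$, and let $j_1$ be the largest index with $s_{j_1}\le1$. Then
\begin{equation}\label{eq:betaj}
\beta_{s_{j+1}}\lesssim\cT\big(1+\min\{j,|\log s_j|\}\big),\qquad 0\le j\le j_1 .
\end{equation}

\textbf{Step 2.} Decay of the energy along the neck.

Let $d_j$ be the integral of $|\nabla u|^2$ over the annulus $s_j<r<s_{j+1}$. We claim that, for some fixed $\nu>0$,
\begin{equation}\label{eq:dj}
d_j^{1/2}\lesssim2^{-\nu j}+s_j^\nu(1+\cT),\qquad 0\le j\le j_1 .
\end{equation}
Lemma \ref{lem:bochner} with $\zeta=\chi(r/2)\chi(2r/3)$, or any fixed cut-off equal to one on $r\le2$ and vanishing for $r\ge3$, is applied as follows. Taking $\zeta=1$ on $r\le2$ and $\zeta=0$ on $r\ge3$, we obtain $\|B\|_{L^4(r<2)}\lesssim\cT+\eps$. Hence
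\begin{equation}\label{eq:Bs}
\int_{r<s}|B|^2\dd x\lesssim s(1+\cT)^2,\qquad s\le2 .
\end{equation}
By \eqref{eq:cU} and \eqref{eq:bubble} there is a universal $j_0$ such that $\int_{s_{j_0}<r<2}|\nabla u|^2\le4\pi$. For $j<j_0$ the claim is trivial.

Let $j\ge j_0$, $k_*=\min\{j-j_0,j_1-j\}$ and $\Sigma_k=\sum_{|i-j|\le k}d_i$. For $1\le k\le k_*$, choose one circle in each of the annuli with indices $j\pm k$ whose image has squared length $\lesssim d_{j\pm k}$. Let $\Omega_k$ be the region between the two circles. By \eqref{eq:iso}, the integral $\int_{\Omega_k}\omega$ lies within $C(d_{j-k}+d_{j+k})$ of $4\pi\Z$. Its modulus is at most $2\pi$, so it is itself bounded by $C(d_{j-k}+d_{j+k})$. From $|\nabla u|^2=|B|^2-2\omega$ and \eqref{eq:Bs} we obtain
\[
\Sigma_{k-1}\le C(\Sigma_k-\Sigma_{k-1})+Cs_{j+k}(1+\cT)^2 .
\]
Choose $\nu\in(0,\frac12]$ with $C/(C+1)\le2^{-4\nu}$. Since $s_{j+k}\le1$,
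\[
\Sigma_{k-1}\le2^{-4\nu}\big(\Sigma_k+2^{2\nu k}s_j^{2\nu}(1+\cT)^2\big).
\]
Iteration gives $d_j=\Sigma_0\lesssim2^{-4\nu k_*}+s_j^{2\nu}(1+\cT)^2$. As $2^{j-j_1}\le2s_j$, this proves \eqref{eq:dj}.

\textbf{Step 3.} Summation.

On $\Omega$ we have $|B|=\beta$. By the Cauchy-Schwarz inequality on each annulus, the two integrals in \eqref{eq:neck} are bounded by constant multiples of
\[
\sum_{j=0}^{j_1}d_j^{1/2}\qquad\text{and}\qquad\sum_{j=0}^{j_1}\beta_{s_{j+1}}d_j^{1/2}.
\]
The sums $\sum(1+j)2^{-\nu j}$ and $\sum(1+|\log s_j|)s_j^\nu$ are bounded independently of $\lambda$. Hence \eqref{eq:betaj} and \eqref{eq:dj} give \eqref{eq:neck}.
\end{proof}

\section{Motion of the bubble}\label{sec:motion}

\subsection{A truncated Cauchy transform}
We first select centres that move at a controlled speed.

\begin{lemma}\label{lem:path}
There is a continuous, piecewise $C^1$ path $(a(t),\lambda(t))$ of centres of $u(t)$ with $|\dot a|+|\dot\lambda|\lesssim\cT$.
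\end{lemma}

\begin{proof}
Let $s(t)=\int_0^t\cT$, so that $\|u(t)-u(t')\|_{L^2(\D_4)}\le|s(t)-s(t')|$. Start with $t^0=0$. Given $t^k$, choose a bubble $(a_k,\lambda_k,R_k)$ of $u(t^k)$. Define $t^{k+1}$ by $s(t^{k+1})-s(t^k)=\eta\lambda_k$, as long as this is possible in $[0,t_1]$. The process stops after finitely many steps, because \eqref{eq:bubble} implies $\lambda_k\gtrsim1/\sup|\nabla u|$.

Between consecutive nodes, interpolate $(a_k,\lambda_k)$ linearly in the variable $s$. After the last node, keep the value constant. By Lemma \ref{lem:stable}, on the interval starting at $t^k$ both the path and the parameters of every bubble of $u(t)$ stay within $\lambda_k/10$ of $(a_k,\lambda_k)$. Thus the path consists of centres, and $|\dot a|+|\dot\lambda|\le\cT/(10\eta)$.
\end{proof}

From now on $y=x-a(t)\in\C$, $r=|y|$ and $\tilde u(t,y)=u(t,a(t)+y)$. Let $\bar u(t,r)$ be the mean of $\tilde u$ over the circle of radius $r$. For $p,Y\in\R^3$ put
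\[
\vartheta_p(Y)=\ip{Y,e_1}+i\ip{Y,p\times e_1}.
\]
Then $\vartheta_{e_3}(Y)=Y_1+iY_2$. Moreover
\begin{equation}\label{eq:theta}
\vartheta_p(p\times Y)=i\,\vartheta_p(Y)\qquad\text{if }|p|=1\text{ and }Y\perp p .
\end{equation}
Define
\[
K(t,y)=\frac{h(t,r)}{y},\qquad h=\chi\Big(\frac r\ell\Big)-\chi\Big(\frac r{\lambda(t)}\Big),\qquad \cZ(t)=\int K\,\vartheta_{\bar u}(\tilde u)\dd y .
\]
The kernel $K$ is supported in $\lambda\le r\le2\ell$ and has mean zero on circles. Evaluating $\vartheta$ at $\bar u$ adapts the complex structure to the value of $u$ at each scale. This matters because $u$ need not stay near $e_3$ along a very long neck.

\begin{lemma}\label{lem:Z}
For all $t$ we have $\cZ(t)=\cZ(0)+2\pi(\alpha-i)\,b\,\eps t+o(\eps)$.
\end{lemma}

\begin{proof}
Since $K$ and $\partial_tK$ have mean zero on circles,
\[
\dot\cZ=\int K\,\vartheta_{\bar u}(\partial_t\tilde u)\dd y+i\int K\ip{\tilde u-\bar u,\partial_t\bar u\times e_1}\dd y+\int\partial_tK\,\vartheta_{\bar u}(\tilde u-\bar u)\dd y .
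\]
Poincar\'e's inequality on circles gives $\|(\tilde u-\bar u)/r\|\le\|\nabla u\|\le C_0$. By Lemma \ref{lem:path}, both $\partial_t\tilde u=\partial_tu+\nabla_{\dot a}u$ and $\partial_t\bar u$ have $L^2$ norm $O(\cT)$ on $r<1$. Hence the second integral is $O(\cT)$, and replacing $\vartheta_{\bar u}$ by $\vartheta_{\tilde u}$ in the first integral costs $O(\cT)$. The function $\partial_tK$ is $O(|\dot\lambda|\lambda^{-2})$ and is supported in $r\le2\lambda$, so the third integral is $O(\cT)$.

By Lemma \ref{lem:neck} and (A1),
\[
\int|K||\nabla_{\dot a}u|\lesssim\cT(1+\cT),\qquad \int|K||f|\lesssim\mu(1+\cT)+\eps\cT .
\]
Inserting the equation and using \eqref{eq:theta}, we arrive at
\begin{equation}\label{eq:Zdot}
\dot\cZ=(\alpha-i)\int K\,\vartheta_u(\tau)\dd x+O(\mu+\cT+\cT^2).
\end{equation}

By \eqref{eq:basic} and \eqref{eq:theta},
\[
\vartheta_u(\tau)=\vartheta_u(D_1B)+i\vartheta_u(D_2B)=(\partial_1+i\partial_2)\big[\vartheta_u(B)\big]+O(|B||\nabla u|).
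\]
Since $1/y$ is holomorphic on the support of $h$, we have $(\partial_1+i\partial_2)K=\partial_rh/r$. Integrating by parts and using \eqref{eq:neck},
\[
\int K\,\vartheta_u(\tau)\dd x=-\int\frac{\chi'(r/\ell)}{\ell r}\,\vartheta_u(B)\dd x+\int\frac{\chi'(r/\lambda)}{\lambda r}\,\vartheta_u(B)\dd x+O(\cT+\cT^2).
\]
The second integral on the right is $O(\cT)$ by \eqref{eq:core}. In the first, the kernel $-\chi'(r/\ell)/(\ell r)$ has mass $2\pi$ and $L^2$ norm $O(1/\ell)$, while
\[
\vartheta_u(B)=\eps b+O\big(|B-\eps b|+\eps|u-e_3|\big).
\]
By \eqref{eq:ell} and Lemma \ref{lem:rough}, the first term equals $2\pi\eps b+o(\eps)$. We integrate \eqref{eq:Zdot} in time and apply \eqref{eq:T}.
\end{proof}

The next proposition is the rigorous form of \eqref{eq:ODE}. It makes no assumption on the size of the bubble at intermediate times. Set
\[
z_\theta(t)=\sigma e^{i\theta}+\tfrac12(\alpha-i)\,b\,t .
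\]

\begin{proposition}\label{prop:law}
Fix $\delta>0$. Let $u$ be admissible with helicity $\theta$, and let $t\in[0,t_1]$ satisfy $|z_\theta(t)|\ge\delta$. Then every bubble $(a',\lambda',R)$ of $u(t)$ satisfies
\[
\lambda'=\big(|z_\theta(t)|+o(1)\big)\frac\eps{|\log\eps|},\qquad R=R_{\arg z_\theta(t)}+o(1).
\]
\end{proposition}

\begin{proof}
We evaluate $\cZ(t)$ in terms of an arbitrary bubble $(a',\lambda',R)$ of $u(t)$. Let $w=u-\cU$, and let bars denote means over circles about $a(t)$. Since $(a,\lambda)$ is a centre,
\begin{equation}\label{eq:tail}
\cU=Re_3+\frac{2\lambda'}{r^2}Ry+O\Big(\frac{\lambda^2}{r^2}\Big)\qquad\text{for }r\ge\lambda .
\end{equation}
The remainder contributes $O(\lambda)=o(\eps)$ to $\cZ$. The contribution of $w$ is at most
\[
C\int|K||w-\bar w|\lesssim\ell\,\|\nabla w\|_{L^2(\D_4)}=o(\eps).
\]
Therefore
\begin{equation}\label{eq:Zform}
\cZ(t)=2\lambda'\int\frac{h}{r^2y}\,\vartheta_{\bar u}(Ry)\dd y+o(\eps),\qquad |\cZ(t)|\lesssim\lambda'|\log\lambda'|+o(\eps).
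\end{equation}

Suppose now that $\lambda'\ge\eps^2$, and let $p=\bar w(\lambda)$. By Poincar\'e's inequality, $w-p$ has root mean square $O(\eps)$ on the disc $r<\lambda$. From $|\cU+w|=|\cU|$ we get
\[
2\ip{\cU,p}+|p|^2=O(|w-p|).
\]
On this disc the components of $\cU$ and the constant function are linearly independent. This holds uniformly, since the rescaled parameters range over a compact set. Hence $p=O(\eps)$. For $\lambda\le r\le2$,
\[
|\bar w(r)-p|\lesssim\|\nabla w\|_{L^2(\D_4)}\big(\log(r/\lambda)\big)^{1/2}\lesssim\eps|\log\eps|^{1/2}.
\]
With \eqref{eq:tail} this gives $\bar u(r)=Re_3+o(1)+O(\lambda^2/r^2)$. By Lemma \ref{lem:rough}, $\bar u(r)=e_3+O(\eps)$ for some $r\in(1,2)$. Thus $Re_3=e_3+o(1)$, so $R=R_\phi+o(1)$ for some angle $\phi$, and
\[
\vartheta_{\bar u}(Ry)=\big(e^{i\phi}+o(1)+O(\lambda^2/r^2)\big)\,y .
\]
By \eqref{eq:ell}, $\int hr^{-2}\dd y=2\pi\log(\ell/\lambda)+O(1)=(2\pi+o(1))|\log\lambda'|$. Hence \eqref{eq:Zform} becomes
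\begin{equation}\label{eq:Zbubble}
\cZ(t)=4\pi\lambda'|\log\lambda'|\big(e^{i\phi}+o(1)\big)+o(\eps)\qquad\text{whenever }\lambda'\ge\eps^2 .
\end{equation}

At $t=0$ we apply \eqref{eq:Zbubble} to the bubble $(0,\lambda_0,R_\theta)$ and find $\cZ(0)=4\pi\eps\sigma e^{i\theta}+o(\eps)$. By Lemma \ref{lem:Z},
\[
\cZ(t)=4\pi\eps\,z_\theta(t)+o(\eps).
\]
If $|z_\theta(t)|\ge\delta$, then the inequality in \eqref{eq:Zform} forces $\lambda'\ge\eps^2$, and \eqref{eq:Zbubble} applies at time $t$. It shows that $\lambda'|\log\lambda'|=(|z_\theta(t)|+o(1))\eps$ and $\phi=\arg z_\theta(t)+o(1)$. In particular $|\log\lambda'|=(1+o(1))|\log\eps|$, and the claim follows.
\end{proof}

\subsection{The topological obstruction}

\begin{proposition}\label{prop:top}
Assume $\sigma<\frac12|(\alpha-i)b|$. For small $\eps$ there is no family $\{u_\theta\}_{\theta\in\R/2\pi\Z}$ such that each $u_\theta$ is admissible on $[0,1]$ with helicity $\theta$ and the map $(t,\theta)\mapsto u_\theta(t)\in L^2(\D_4)$ is continuous.
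\end{proposition}

\begin{proof}
Suppose such a family exists. For each point $p=(t,\theta)$ of the cylinder $[0,1]\times\R/2\pi\Z$, choose a bubble $(a_p,\lambda_p,R_p)$ of $u_\theta(t)$. Choose also an open neighbourhood $O_p$ of $p$ on which the family stays within $\eta\lambda_p$ of $u_\theta(t)$ in $L^2(\D_4)$. Let $\{\phi_p\}$ be a finite partition of unity subordinate to this cover, and put $\mathcal A=\sum_p\phi_pR_p$.

By Lemma \ref{lem:stable}, the continuous matrix field $\mathcal A$ satisfies $|\mathcal A(t,\theta)-R|\le\frac1{10}$ for the rotation $R$ of \emph{every} bubble of $u_\theta(t)$. A matrix at distance less than one from a rotation has positive determinant. So $\mathcal A$ takes values in $GL_3^+(\R)$.

At $t=0$, linear interpolation shows that the loop $\mathcal A(0,\cdot)$ is homotopic in $GL_3^+(\R)$ to $\theta\mapsto R_\theta$. This loop generates $\pi_1(GL_3^+(\R))=\pi_1(SO(3))=\Z/2\Z$.

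At $t=1$, the points $z_\theta(1)$ form a circle of radius $\sigma$ about $\frac12(\alpha-i)b$. This circle neither meets nor encloses the origin. By Proposition \ref{prop:law}, the loop $\mathcal A(1,\cdot)$ is within distance $\frac15$ of $\theta\mapsto R_{\arg z_\theta(1)}$, and hence homotopic to it. The latter loop is contractible, because $\arg z_\theta(1)$ has a continuous periodic real branch. Since $\mathcal A$ is a homotopy between $\mathcal A(0,\cdot)$ and $\mathcal A(1,\cdot)$, we have a contradiction.
\end{proof}

\section{Proofs of the main theorems}\label{sec:proofs}

\subsection{Energy loss at a singular time}
The following lemma is a version of the classical bubbling analysis \cite{Struwe,Harpes}. We include a proof that covers \eqref{eq:general}.

\begin{lemma}\label{lem:bubbling}
Let $N$ solve \eqref{eq:general} with $T^*<\infty$. Then $N(t)$ converges in $L^2$ to some $N_*\in\cM$ as $t\uparrow T^*$. There are $t_n\uparrow T^*$, $x_n\in\R^2$ and $r_n\to0$ such that $N(t_n,x_n+r_n\,\cdot)$ converges in $H^1_{\rm loc}$ to a harmonic map with exchange energy at least $4\pi$. Moreover
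\[
\lim_{n\to\infty}\Eex(N(t_n))\ge\Eex(N_*)+4\pi m,
\]
where $m=|Q(N(0))-Q(N_*)|$ if the two degrees differ, and $m=2$ otherwise.
\end{lemma}

\begin{proof}
The first assertion follows from Lemma \ref{lem:local}(ii). By parts (ii) and (iii) of that lemma, there are times $t_n\uparrow T^*$ at which
\begin{equation}\label{eq:tn}
\|\nabla N\|_{L^4}^4\ge n(1+\|\tau\|^2).
\end{equation}
We use the identity $\|\nabla^2N\|^2=\|\tau\|^2+\|\nabla N\|_{L^4}^4$ and Struwe's inequality \cite{Struwe},
\[
\|\nabla N\|_{L^4}^4\le C\Big(\sup_x\int_{x+\D_r}|\nabla N|^2\Big)\big(\|\nabla^2N\|^2+r^{-2}\|\nabla N\|^2\big).
\]
Let $r_n\in(0,\infty]$ be the largest radius for which the supremum at time $t_n$ is at most $1/(2C)$. Then $\|\nabla N\|_{L^4}^4\le\|\tau\|^2+C'r_n^{-2}$. By \eqref{eq:tn}, $r_n\to0$ and $r_n\|\tau\|\to0$, while $r_n\|\nabla^2N\|$ stays bounded.

Choose $x_n$ so that $\int_{x_n+\D_{r_n}}|\nabla N|^2\ge1/(4C)$. A subsequence of the rescaled maps converges in $H^1_{\rm loc}$ to a non-constant harmonic map $\Psi:\R^2\to\Sp$ of finite energy. Such a map extends to the sphere \cite{SU} and is holomorphic or antiholomorphic \cite[(11.5)]{EL}. In particular $\Eex(\Psi)\ge4\pi$.

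Write $\Eex=I_++I_-$, where
\[
I_\pm(N)=\tfrac14\|\partial_1N\mp J\partial_2N\|^2=\tfrac12\Eex(N)\pm2\pi Q(N).
\]
Along a subsequence, let $d_\pm=\lim I_\pm(N(t_n))-I_\pm(N_*)$. We use strong convergence on the discs $x_n+\D_{\Lambda r_n}$ and weak lower semicontinuity on their complements. Letting $\Lambda\to\infty$ gives $d_\pm\ge I_\pm(\Psi)$. Hence $d_\pm\ge0$ and $\max\{d_+,d_-\}\ge4\pi$. On the other hand, $d_+-d_-=4\pi(Q(N(0))-Q(N_*))$. Together these give $d_++d_-\ge4\pi m$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:collapse}}
Let $N$ solve \eqref{eq:N} with initial datum $\widehat U_{\lambda e^{i\theta}}$. By Lemma \ref{lem:local}(ii),
\begin{equation}\label{eq:total}
\Eex(N(t))\le4\pi+o(1)\qquad\text{for }t\le Lt_\lambda,\ t<T^*,
\end{equation}
uniformly in $\theta$ as $\lambda\to0$.

\textbf{Step 1.} Removal of the DMI and the current.

Let $v_0=v(0,0)\in\C$ and $c=(1-i\gamma)v_0$. Define
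\[
P(x)=\exp\big(-\kappa\chi(|x|)(x_1A_1+x_2A_2)\big),\qquad \widehat N(t,x)=P(x)N(t,x+ct).
\]
Then \eqref{eq:b} gives $b=2\kappa e_2=2i\kappa$. Put $\Gamma(t,x)=S(t,x+ct)P(x)^{-1}$. By \eqref{eq:N},
\[
\partial_t\widehat N=\Gamma^{-1}F\big(t,x+ct+X(t),\Gamma\widehat N\big)+\nabla_c\widehat N+O(1).
\]
For the effective field we compute
\[
\Gamma^{-1}\bH(\Gamma\widehat N)=\Delta\widehat N+2\sum_{j=1}^2\big(\Gamma^{-1}\partial_j\Gamma-\kappa\Gamma^{-1}A_j\Gamma\big)\partial_j\widehat N+O(1).
\]
At $(t,x)=(0,0)$ we have $\Gamma=I$ and $\partial_j\Gamma=\kappa A_j$. The coefficients in the sum are therefore $O(|x|)+o(1)$ as $t\to0$. The same bound holds for $v(t,x+ct+X(t))-v_0$. Finally, the identities $J\partial_1\widehat N=JB-\partial_2\widehat N$ and $J\partial_2\widehat N=\partial_1\widehat N-B$, with $B=B(\widehat N)$, give
\[
\nabla_{v_0}\widehat N+\gamma J\nabla_{v_0}\widehat N=\nabla_c\widehat N+O(|B|).
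\]
Altogether, as $t\to0$,
\begin{equation}\label{eq:hatN}
\big|\partial_t\widehat N-(\alpha-J)\tau(\widehat N)\big|\le C(1+|B|)+\big(C|x|+o(1)\big)|\nabla\widehat N| .
\end{equation}

\textbf{Step 2.} Existence of a collapsing skyrmion.

Set $\eps=(Lt_\lambda)^{1/2}$ and $u_\theta(t,x)=\widehat N(\eps^2t,\eps x)$. Then \eqref{eq:hatN} implies (A1), and \eqref{eq:total} implies (A2). Assumption (A3) holds with $\lambda_0=\lambda/\eps$. Since $|\log\eps|=(\frac12+o(1))|\log\lambda|$, we find
\[
\sigma=\frac{|\kappa|\sqrt{1+\alpha^2}}L,\qquad z_\theta(t)=\sigma e^{i\theta}+\kappa(1+i\alpha)\,t .
\]
Thus $u_\theta$ is admissible on $[0,t_1]$ whenever $t_1\le1$ and $\eps^2t_1<T^*$. As $L>1$, we have $\sigma<\frac12|(\alpha-i)b|$.

If $\Theta_\lambda$ were empty, all $u_\theta$ would be admissible on $[0,1]$. They would depend continuously on $\theta$ by Lemma \ref{lem:local}(i). For small $\lambda$ this contradicts Proposition \ref{prop:top}.

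\textbf{Step 3.} Time and helicity of the collapse.

Let $\theta\in\Theta_\lambda$ and $T=T^*/\eps^2\le1$. We claim that $z_\theta(T)=o(1)$ uniformly. Otherwise $|z_\theta(T)|\ge2\delta>0$ along a sequence $\lambda\to0$. By Proposition \ref{prop:law}, for all $t$ close to $T$ the bubbles of $u_\theta(t)$ then have scale at least $\eps^2$.

Consider the rescaled map $x\mapsto N(\eps^2t,\eps x+\eps^2ct)$. The modulus of its gradient differs from $|\nabla u_\theta(t)|$ by $O(\eps)$. By \eqref{eq:bubble}, its exchange energy in $\D_4$ is $4\pi+o(1)$. By \eqref{eq:total}, its energy outside $\D_4$ is $o(1)$. By \eqref{eq:cU} and \eqref{eq:bubble}, its energy in every disc of radius $\eps^3$ is therefore $o(1)$, for all $t$ close to $T$. This contradicts the concentration in Lemma \ref{lem:bubbling} and proves the claim.

The relation $\sigma e^{i\theta}+\kappa(1+i\alpha)T=o(1)$ means that $T\to1/L$ and $\theta\to\theta_*$. In particular $T^*=(1+o(1))t_\lambda$.

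Lemma \ref{lem:bubbling} and \eqref{eq:total} give $\Eex(N_*)=o(1)$. The limit $M_*$ is a translate of $S(T^*)N_*$, and $\|\nabla S(T^*)\|=o(1)$. Hence $\Eex(M_*)=o(1)$. Since $4\pi|Q|\le\Eex$, we conclude that $Q(M_*)=0$. \qed

\subsection{Proof of Theorem \ref{thm:general}}
By density we may assume $M^b\in\cM_c$. We use only the form \eqref{eq:general} of the equation, which is preserved by translations and by the reflection $x_2\mapsto-x_2$. The reflection reverses the degree. It therefore suffices to lower the degree by one, and we may assume $M^b=e_3$ on $\D_1$.

Let $P(x)=\exp(x_1A_2)$, so that $b=e_1=1$. Let $\sigma=\frac14$ and $\lambda_0=\sigma\eps/|\log\eps|$, and define
\[
\Psi_\theta(x)=\exp\big(\eps\chi(\eps^{1/2}|x|)\,x_1A_2\big)\,\widehat U_{\eps^{1/2}\lambda_0e^{i\theta}}(\eps^{1/2}x).
\]
This map has degree $-1$, equals $e_3$ for $|x|\ge2\eps^{-1/2}$, and has the form required in (A3). The gradient of the rotation factor has $L^2$ norm $O(\eps^{1/2})$, so $\Eex(\Psi_\theta)=4\pi+o(1)$.

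Put $M_\theta=\Psi_\theta(\cdot/\eps^2)$ on $\D_1$ and $M_\theta=M^b$ elsewhere. Then $M_\theta\in\cM_c$ has degree $Q(M^b)-1$ and differs from $M^b$ only on a disc of radius $2\eps^{3/2}$. The DMI and potential energies of this disc tend to zero, for either orientation. Uniformly in $\theta$,
\[
\|M_\theta-M^b\|\to0,\qquad E(M_\theta)\to E(M^b)+4\pi .
\]
Let $N_\theta$ be the solution with datum $M_\theta$, and let $u_\theta(t,x)=N_\theta(\eps^4t,\eps^2x)$. By \eqref{eq:general}, assumption (A1) holds with $\mu=C\eps^2$. Assumption (A2) follows from Lemma \ref{lem:local}(ii). Since $\sigma<\frac12|\alpha-i|$, Proposition \ref{prop:top} and Lemma \ref{lem:local}(i) show that $T^*(M_\theta)\le\eps^4$ for some $\theta$, once $\eps$ is small. \qed

\subsection{Proof of Theorem \ref{thm:threshold}}
Part (ii) follows from Theorem \ref{thm:general}, applied to a background $M^b$ of degree $q\pm1$ with $E(M^b)+4\pi<\cE$. That theorem also shows that
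\begin{equation}\label{eq:subadd}
\cE_{k\pm1}\le\cE_k+4\pi\qquad\text{for all }k\in\Z .
\end{equation}

For (i), suppose that $Q(M_0)=q$ and $T^*(M_0)<\infty$. Then $M_0$ is not an equilibrium. The identity $\ddt E(M)=-\alpha\|M\times\bH(M)\|^2$ therefore gives $E(M_0)>\lim_{t\uparrow T^*}E(M(t))$. The DMI and potential terms are continuous along sequences that converge in $L^2$ and are bounded in $H^1$. With $q_*=Q(M_*)$, Lemma \ref{lem:bubbling} yields
\[
E(M_0)>E(M_*)+4\pi m\ge\cE_{q_*}+4\pi m .
\]
If $q_*=q$, then $m=2$, and \eqref{eq:subadd} gives $E(M_0)>\cE_{q+1}+4\pi$. If $q_*=q\pm m$ with $m\ge1$, then $m-1$ applications of \eqref{eq:subadd} give $E(M_0)>\cE_{q\pm1}+4\pi$. In both cases $E(M_0)>\cE_q^*$. \qed

\appendix
\section{Preliminary estimates}\label{sec:appendix}

\subsection{Useful formulae}
For a vector field $Y$ tangent to $\Sp$ along $u$, let $D_jY=\partial_jY+\ip{Y,\partial_ju}u$ be the covariant derivative, and define $D_t$ in the same way. These derivatives commute with $J$. We also have $D_1\partial_2u=D_2\partial_1u$ and $D_t\partial_ju=D_j\partial_tu$. Hence
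\begin{equation}\label{eq:basic}
|B|^2=|\nabla u|^2+2\omega,\qquad \tau=(D_1+JD_2)B,\qquad D_tB=(D_1-JD_2)\partial_tu .
\end{equation}
The formal adjoint of $D_1-JD_2$ is $-(D_1+JD_2)$. For a Lipschitz weight $\rho$ with sufficient decay, this gives
\begin{equation}\label{eq:weighted}
\frac12\ddt\int|B|^2\rho\dd x=-\int\ip{\tau,\partial_tu}\rho\dd x-\int\ip{\partial_1\rho\,B+\partial_2\rho\,JB,\partial_tu}\dd x .
\end{equation}
From $\partial_t\omega=\partial_1\ip{u,\partial_tu\times\partial_2u}+\partial_2\ip{u,\partial_1u\times\partial_tu}$ we obtain, for weights $\phi$ of the same kind,
\begin{equation}\label{eq:charge}
\Big|\ddt\int\phi\,\omega\dd x\Big|\le\int|\nabla\phi||\partial_tu||\nabla u|\dd x .
\end{equation}
The curvature of the sphere gives $[D_1,D_2]Y=-\omega JY$. For compactly supported Lipschitz $Y$, integration by parts shows that $2\int\ip{D_1Y,JD_2Y}=-\int\omega|Y|^2$. With \eqref{eq:basic},
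\begin{equation}\label{eq:bochner}
\int\Big(|D_1Y|^2+|D_2Y|^2+\frac12|\nabla u|^2|Y|^2\Big)\dd x=\int\Big(|(D_1+JD_2)Y|^2+\frac12|B|^2|Y|^2\Big)\dd x .
\end{equation}

Suppose $u$ is smooth on a closed disc $\D$ and the curve $u|_{\partial\D}$ has length $l$. Then
\begin{equation}\label{eq:iso}
\operatorname{dist}\Big(\int_\D\omega\dd x,\ 4\pi\Z\Big)\le Cl^2 .
\end{equation}
For $l\ge1$ this is trivial. For $l<1$, the geodesic cone over the curve from one of its points has area $O(l^2)$, and it closes $u|_\D$ to a surface of integer degree.

We use the following rigidity estimate of Bernand-Mantel, Muratov and Simon \cite[Theorem 2.4]{BMS}; see also \cite{ToppingRigidity}. It is stated there for degree $+1$, and the form below follows by changing the sign of the map.

\begin{theorem}\label{thm:rigidity}
There is a universal constant $C$ with the following property. For every $u\in H^1_{\rm loc}(\R^2;\Sp)$ with $\nabla u\in L^2$ and $Q(u)=-1$, some map $\cU$ of the form \eqref{eq:cU} satisfies
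\[
\|\nabla(u-\cU)\|^2\le C\big(\Eex(u)-4\pi\big).
\]
\end{theorem}

\subsection{Local solutions}

\begin{lemma}\label{lem:local}
For $N_0\in\cM^\infty$, equation \eqref{eq:general} has a unique maximal solution $N:[0,T^*)\to\cM^\infty$ such that $N-e_3$ is $C^1$ in time with values in every $H^k$. It has the following properties.
\begin{enumerate}[label=(\roman*)]
\item If $T<T^*$ and $N_0^n\to N_0$ in $H^4$ with $N_0^n\in\cM^\infty$, then the corresponding solutions exist on $[0,T]$ for large $n$ and converge to $N$ in $C([0,T];L^2)$.
\item For $T<\infty$ and $t<\min\{T,T^*\}$,
\[
\|N(t)-e_3\|_{H^1}^2+\int_0^t\big(\|\tau\|^2+\|\partial_tN\|^2\big)\dd s\le C,\qquad \Eex(N(t))\le\Eex(N_0)+Ct .
\]
The constant $C$ depends only on $T$, the coefficients and a bound for $\|N_0-e_3\|_{H^1}$.
\item If $T^*<\infty$, then $\int_0^{T^*}\|\nabla N\|_{L^4}^4\dd t=\infty$.
\end{enumerate}
\end{lemma}

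\begin{proof}
This is standard, and we recall the estimates. Write the equation as
\[
\partial_tN=(\alpha-N\times)\Delta N+\alpha|\nabla N|^2N+G,
\]
with $G$ extended off the sphere so that $\ip{G,N}=0$. The symmetric part of the leading coefficient is $\alpha I$, so the system is strongly parabolic. The mollification method of \cite[Chapter 15, Sections 7--8]{Taylor} gives a local solution, on a time interval determined by $\|N_0-e_3\|_{H^3}$. The constraint is preserved because $|N|^2-1$ solves a linear homogeneous parabolic equation.

Moser's product and commutator inequalities yield
\begin{equation}\label{eq:tame}
\ddt\|N-e_3\|_{H^k}^2\le C_k\big(1+\|\nabla N\|_{L^\infty}^2\big)\big(1+\|N-e_3\|_{H^k}^2\big).
\end{equation}
For two solutions that are bounded in $H^3$, we have $\ddt\|N-N'\|^2\le C\|N-N'\|^2$. This gives uniqueness. It also gives (i): as long as $\|N^n-N\|_{H^3}\le1$, estimate \eqref{eq:tame} bounds $N^n-e_3$ in $H^4$, and interpolation then shows that $N^n-N\to0$ in $H^3$.

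For (ii), note that $\|G\|^2\le C(1+\|N-e_3\|_{H^1}^2)$ and
\[
\ddt\Eex(N)+\frac\alpha2\|\tau\|^2\le C\|G\|^2,\qquad \ddt\|N-e_3\|^2\le C\|N-e_3\|\big(\|\tau\|+\|G\|\big).
\]
Gronwall's inequality gives the stated bounds.

For (iii), differentiate the equation and test with $-\nabla\Delta N$. The term $N\times\nabla\Delta N$ drops out. We use $|\nabla N|^2\le|\Delta N|$ and Ladyzhenskaya's inequality in the form
\[
\int|\nabla N|^2|\nabla^2N|^2\dd x\le C\|\nabla N\|_{L^4}^2\|\Delta N\|\|\nabla\Delta N\| .
\]
Together with (ii), this gives
\[
\ddt\|\Delta N\|^2+\frac\alpha2\|\nabla\Delta N\|^2\le C\big(1+\|\nabla N\|_{L^4}^4\big)\big(1+\|\Delta N\|^2\big).
\]
If the integral in (iii) were finite, then $\nabla N\in L^2(0,T^*;H^2)\subset L^2(0,T^*;L^\infty)$. By \eqref{eq:tame} the solution would extend beyond $T^*$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BRS} B. Barton-Singer, C. Ross and B. J. Schroers, \emph{Magnetic skyrmions at critical coupling}, Comm. Math. Phys. 375 (2020).

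\bibitem{vdBW} J. B. van den Berg and J. F. Williams, \emph{(In-)stability of singular equivariant solutions to the Landau-Lifshitz-Gilbert equation}, European J. Appl. Math. 24 (2013).

\bibitem{BMS} A. Bernand-Mantel, C. B. Muratov and T. M. Simon, \emph{A quantitative description of skyrmions in ultrathin ferromagnetic films and rigidity of degree $\pm1$ harmonic maps from $\R^2$ to $\Sp$}, Arch. Ration. Mech. Anal. 239 (2021).

\bibitem{BMSl} A. Bernand-Mantel, C. B. Muratov and V. V. Slastikov, \emph{A micromagnetic theory of skyrmion lifetime in ultrathin ferromagnetic films}, Proc. Natl. Acad. Sci. USA 119 (2022).

\bibitem{CDY} K.-C. Chang, W. Y. Ding and R. Ye, \emph{Finite-time blow-up of the heat flow of harmonic maps from surfaces}, J. Differential Geom. 36 (1992).

\bibitem{ChungHan} P.-H. Chung and D. Han, \emph{Continuation and threshold global strong solutions for the two-dimensional Landau-Lifshitz-Gilbert equation}, arXiv:2610.02714.

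\bibitem{DPW} J. D\'avila, M. del Pino and J. Wei, \emph{Singularity formation for the two-dimensional harmonic map flow into $S^2$}, Invent. Math. 219 (2020).

\bibitem{DM} L. D\"oring and C. Melcher, \emph{Compactness results for static and dynamic chiral skyrmions near the conformal limit}, Calc. Var. Partial Differential Equations 56 (2017).

\bibitem{EL} J. Eells and L. Lemaire, \emph{A report on harmonic maps}, Bull. London Math. Soc. 10 (1978).

\bibitem{GJM} B. Goldys, C. Jiao and C. Melcher, \emph{Stochastic Landau-Lifshitz-Gilbert equations for frustrated magnets under fluctuating currents}, arXiv preprint (2023).

\bibitem{GLT} B. Goldys, K.-N. Le and T. Tran, \emph{A finite element approximation for the stochastic Landau-Lifshitz-Gilbert equation}, J. Differential Equations 260 (2016).

\bibitem{GuoHong} B. Guo and M.-C. Hong, \emph{The Landau-Lifshitz equation of the ferromagnetic spin chain and harmonic maps}, Calc. Var. Partial Differential Equations 1 (1993).

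\bibitem{Harpes} P. Harpes, \emph{Uniqueness and bubbling of the 2-dimensional Landau-Lifshitz flow}, Calc. Var. Partial Differential Equations 20 (2004).

\bibitem{Hocquet} A. Hocquet, \emph{Finite-time singularity of the stochastic harmonic map flow}, Ann. Inst. Henri Poincar\'e Probab. Stat. 55 (2019).

\bibitem{Melcher} C. Melcher, \emph{Chiral skyrmions in the plane}, Proc. R. Soc. A 470 (2014).

\bibitem{MRR} F. Merle, P. Rapha\"el and I. Rodnianski, \emph{Blowup dynamics for smooth data equivariant solutions to the critical Schr\"odinger map problem}, Invent. Math. 193 (2013).

\bibitem{RS} P. Rapha\"el and R. Schweyer, \emph{Stable blowup dynamics for the 1-corotational energy critical harmonic heat flow}, Comm. Pure Appl. Math. 66 (2013).

\bibitem{SU} J. Sacks and K. Uhlenbeck, \emph{The existence of minimal immersions of 2-spheres}, Ann. of Math. 113 (1981).

\bibitem{Struwe} M. Struwe, \emph{On the evolution of harmonic mappings of Riemannian surfaces}, Comment. Math. Helv. 60 (1985).

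\bibitem{Taylor} M. E. Taylor, \emph{Partial Differential Equations III: Nonlinear Equations}, 2nd ed., Springer, 2011.

\bibitem{ToppingRepulsion} P. Topping, \emph{Repulsion and quantization in almost-harmonic maps, and asymptotics of the harmonic map flow}, Ann. of Math. 159 (2004).

\bibitem{ToppingRigidity} P. Topping, \emph{A rigidity estimate for maps from $S^2$ to $S^2$ via the harmonic map flow}, Bull. London Math. Soc. 55 (2023).

\bibitem{WZZ} J. Wei, Q. Zhang and Y. Zhou, \emph{Finite-time singularity formations for the Landau-Lifshitz-Gilbert equation in dimension two}, arXiv:2210.05800.

\bibitem{XuZhao} J. Xu and L. Zhao, \emph{Blowup dynamics for smooth equivariant solutions to energy critical Landau-Lifschitz flow}, arXiv:2012.13879.

\end{thebibliography}

\end{document}
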